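\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\CB}{CB}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Cayley--Bacharach sets]{Additive number theory and \\ Cayley--Bacharach sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We apply methods of additive number theory to finite sets in projective space that satisfy the Cayley--Bacharach condition. We prove, in every characteristic, the conjecture of Levinson and Ullery that a small set of this kind lies on a union of linear spaces of small total dimension. In characteristic zero we prove a sharp inverse theorem which places such a set on a curve of small degree, and we use it to answer a question of Picoco. As an application, we determine the $h$-vectors of reduced Gorenstein algebras of socle degree at most $5$.
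\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field and let $r \ge 1$. A non-empty finite set $\Gamma \subseteq \PP^N$ satisfies the \emph{Cayley--Bacharach condition} $\CB(r)$ if every form of degree $r$ that vanishes at all but one of the points of $\Gamma$ vanishes at the last point too. The classical example is a transverse intersection of plane curves of degrees $a$ and $b$, which satisfies $\CB(a+b-3)$; see \cite{EGH} for the history. Much of the recent interest comes from birational geometry. If $X \subseteq \PP^N$ is a smooth complex variety of dimension $m$ and $\omega_X(-r)$ has a non-zero section, then the general fiber of a dominant rational map $X \dashrightarrow \PP^m$ satisfies $\CB(r)$. The geometry of small Cayley--Bacharach sets therefore governs rational maps of small degree \cite{BCD,SU,LU}.

A \emph{plane configuration} is a finite union of linear spaces of positive dimension, and its \emph{dimension} is the sum of their dimensions. The main open problem about small Cayley--Bacharach sets has been the following.

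\begin{conjecture}[Levinson--Ullery \cite{LU}]\label{conj}
If $\Gamma$ satisfies $\CB(r)$ and $|\Gamma| \le (d+1)r+1$, then $\Gamma$ lies on a plane configuration of dimension at most $d$.
\end{conjecture}

The case $d=1$ is due to Bastianelli, Cortini and De Poi \cite{BCD}. Levinson and Ullery proved the conjecture for $r \le 2$, for $d \le 3$, and for $(d,r) = (4,3)$. Le and Linh \cite{LL} treated $d=4$. A companion problem asks for curves in place of linear spaces, with a bound dictated by complete intersections in the plane.

\begin{question}[Picoco \cite{Pic}]\label{quest}
If $\Gamma$ satisfies $\CB(r)$ and $|\Gamma| \le h(r-h+3)-1$, must $\Gamma$ lie on a curve of degree at most $h-1$?
\end{question}

Here and below, curves are reduced but may be reducible. Picoco gave a positive answer for $h \le 5$, extending work of Lopez and Pirola \cite{LP}; see also \cite{SU}. Banerjee \cite{Ban} obtained results on both problems when $r$ is large in terms of $d$ or $h$. To our knowledge, both were open in general.

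Our approach is modeled on Stapledon's work in Ehrhart theory \cite{Sta}. He regards the lattice points that contribute to the $h^*$-polynomial of a simplex as elements of a finite abelian group. Their degree is subadditive, so the Kemperman--Scherk lower bound for sumsets turns into inequalities between the numbers of points of each degree. We follow the same plan, with the group replaced by the algebra $k^\Gamma$ of functions on $\Gamma$. The forms of degree $j$ give a subspace $V^j \subseteq k^\Gamma$, and products of these subspaces take the place of sumsets. Example~\ref{groups} explains how the two settings are related.

We need one definition. Let $H_\Gamma(j) = \dim V^j$ be the Hilbert function of $\Gamma$. We say that $\Gamma$ is \emph{$r$-connected} if $|\Gamma| \ge 2$ and there is no partition $\Gamma = \Gamma' \sqcup \Gamma''$ into non-empty sets with
\[
H_\Gamma(r) = H_{\Gamma'}(r) + H_{\Gamma''}(r).
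\]
This is the analogue of aperiodicity for a sumset. The sets satisfying $\CB(r)$ are exactly the disjoint unions of $r$-connected sets, and an $r$-connected set has $H_\Gamma(r) \le |\Gamma|-1$ (Lemma~\ref{components}).

Our first result holds in every characteristic.

\begin{theorem}\label{planes}
If $\Gamma$ satisfies $\CB(r)$, then it has a partition into $r$-connected sets $\Gamma_1, \ldots, \Gamma_\ell$ whose linear spans have dimensions $n_i \ge 1$ satisfying
\[
|\Gamma_i| \ge n_i r + 2.
\]
In particular, Conjecture~\ref{conj} is true.
\end{theorem}

Equality holds for $nr+2$ points on a rational normal curve of degree $n$. Once the problem has been translated, Theorem~\ref{planes} follows quickly from a linear version of Kneser's addition theorem \cite{MZ,BL}. It can also be deduced from the splitting theorem of Lovitz and Petrov \cite{LoP}. We have not seen either connection noted before.

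The main work of this paper is the corresponding inverse theorem, which describes the sets that come close to equality. It plays the role that the theorems of Vosper and Freiman play for sumsets.

\begin{theorem}\label{curves}
Assume that $k$ has characteristic zero. Let $\Gamma$ be an $r$-connected set whose span has dimension $n$, and let $\alpha$ be an integer with $0 \le \alpha \le \frac{r-1}{2}$. If
\begin{equation}\label{bound}
H_\Gamma(r) \le (n+\alpha) r - \alpha(\alpha+1),
\end{equation}
then $\Gamma$ lies on a connected curve of degree at most $n+\alpha-1$. In particular, this conclusion holds if $|\Gamma| \le (n+\alpha)r + 1 - \alpha(\alpha+1)$.
\end{theorem}

The bound \eqref{bound} is best possible for all $n \ge 2$ and all $1 \le \alpha \le \frac{r-1}{2}$ (Example~\ref{sharp}). Note that the admissible range of $r$ does not depend on $n$. The first few cases are listed in Figure~\ref{table}.

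\begin{figure}[htb]
\begin{tabular}{|l|l|l|l|}
\hline
$\alpha$ & Range & Size of $\Gamma$ & Conclusion \\
\hline
$0$ & $r \ge 1$ & $|\Gamma| \le nr+1$ & no such set exists \\
$1$ & $r \ge 3$ & $|\Gamma| \le (n+1)r-1$ & curve of degree $n$ \\
$2$ & $r \ge 5$ & $|\Gamma| \le (n+2)r-5$ & curve of degree at most $n+1$ \\
$3$ & $r \ge 7$ & $|\Gamma| \le (n+3)r-11$ & curve of degree at most $n+2$ \\
\hline
\end{tabular}
\caption{Theorem~\ref{curves} for an $r$-connected set spanning $\PP^n$.}
\label{table}
\end{figure}

Forgetting the dimension of the span gives the following consequence.

\begin{corollary}\label{picoco}
In characteristic zero, Question~\ref{quest} has a positive answer for all $h$, $r$ and $N$.
\end{corollary}

The proof of Theorem~\ref{curves} rests on a strengthening of Kneser's inequality, in which a comparison of dimensions is replaced by an injective map. Let $R$ be the homogeneous coordinate ring of $\Gamma$.

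\begin{theorem}\label{lefschetz}
Assume that $k$ has characteristic zero and that $\Gamma$ is $r$-connected. Let $A = R/xR$ for a general linear form $x$. Then $u^r \ne 0$ for every non-zero $u \in A_1$, and multiplication by $y^{r-1}$ is an injective map $A_1 \to A_r$ for general $y \in A_1$.
\end{theorem}

This has consequences for Gorenstein algebras. A symmetric sequence $(h_0, \ldots, h_s)$ is an \emph{SI-sequence} if the first differences of $h_0, \ldots, h_{\lfloor s/2 \rfloor}$ are the initial values of the Hilbert function of a standard graded algebra. Migliore and Nagel \cite{MN} showed that every SI-sequence is the $h$-vector of a reduced Gorenstein algebra. They raised the questions of whether other sequences occur, and whether the general Artinian reduction always has the weak Lefschetz property.

\begin{corollary}\label{gorenstein}
Let $R$ be a reduced, standard graded Gorenstein algebra of positive dimension over an algebraically closed field of characteristic zero. Let $A$ be a general Artinian reduction of $R$, with socle degree $s \ge 2$. Then $y^{s-2} \colon A_1 \to A_{s-1}$ is an isomorphism for general $y \in A_1$. Consequently:
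\begin{enumerate}
\item if $s \le 4$, then $A$ has the strong Lefschetz property;
\item for $s \le 5$, the $h$-vectors of such algebras are exactly the SI-sequences.
\end{enumerate}
\end{corollary}

\begin{example}
Stanley \cite{Stan} found an Artinian Gorenstein algebra with Hilbert function $(1,13,12,13,1)$. By Corollary~\ref{gorenstein}, no reduced Gorenstein algebra in characteristic zero has this $h$-vector. Adjoining a variable to Stanley's algebra gives a non-reduced, arithmetically Gorenstein scheme of length $40$ that spans $\PP^{13}$. Since $40 < 13 \cdot 3 + 2$, the inequality of Theorem~\ref{planes} with $r=3$ does not extend to non-reduced schemes.
\end{example}

\begin{remark}
The proof of Theorem~\ref{lefschetz} uses derivations, and we do not know whether Theorem~\ref{curves} holds in positive characteristic.
\end{remark}

The paper is organized as follows. Section~\ref{prelim} fixes notation and interprets $r$-connectedness in terms of stabilizers. Section~\ref{add} presents the linear Kneser theorem, and Section~\ref{proof1} deduces Theorem~\ref{planes}. From then on the characteristic is zero. In Section~\ref{revisit} we prove Theorem~\ref{lefschetz}, and in Section~\ref{proof2} we prove Theorem~\ref{curves} and Corollary~\ref{picoco}. Section~\ref{last} contains the proof of Corollary~\ref{gorenstein} and the examples showing that \eqref{bound} is sharp.

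\section{Preliminaries}\label{prelim}

In this section we translate the Cayley--Bacharach condition into a statement about subspaces of an algebra.

Fix homogeneous coordinates for each point of $\Gamma$. Evaluation then sends forms to elements of the algebra $k^\Gamma$ of functions on $\Gamma$. For subspaces $U, W \subseteq k^\Gamma$, let $UW$ be the span of the products $uw$ with $u \in U$ and $w \in W$. If $V$ is the image of the linear forms, then $V^j$ is the image of the forms of degree $j$, and $R = \bigoplus_{j \ge 0} V^j$. We write $n = \dim V - 1$ for the dimension of the span of $\Gamma$, and set
\[
h_j = H_\Gamma(j) - H_\Gamma(j-1) \qquad (j \ge 1).
\]

The \emph{units} of $k^\Gamma$ are the functions that vanish nowhere. If a subspace contains a unit, then its units form a dense open subset, and so they span it. This applies to every $V^j$.

The \emph{stabilizer} of a subspace $W$ is
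\[
\St(W) = \{ f \in k^\Gamma \mid fW \subseteq W \}.
\]
It is a subalgebra containing $1$. Write $1_{\Gamma'}$ for the indicator function of a subset $\Gamma' \subseteq \Gamma$. By Lagrange interpolation, a subalgebra that contains $f$ contains the indicator function of every level set of $f$. Hence each subalgebra consists of the functions that are constant on the blocks of some partition of $\Gamma$. In particular, $k^\Gamma$ has only finitely many subalgebras.

\begin{lemma}\label{components}
Let $r \ge 1$.
\begin{enumerate}
\item The set $\Gamma$ is $r$-connected if and only if $|\Gamma| \ge 2$ and $\St(V^r) = k$.
\item If $\Gamma$ is $r$-connected, then $H_\Gamma(r) \le |\Gamma|-1$, and $\Gamma$ is $j$-connected for $1 \le j \le r$.
\item The set $\Gamma$ satisfies $\CB(r)$ if and only if it is a disjoint union of $r$-connected sets $\Gamma_i$. These can be chosen so that $H_\Gamma(r) = \sum_i H_{\Gamma_i}(r)$.
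\end{enumerate}
\end{lemma}

\begin{proof}
For a partition $\Gamma = \Gamma' \sqcup \Gamma''$ we have $V^r \subseteq 1_{\Gamma'} V^r \oplus 1_{\Gamma''} V^r$. The two summands have dimensions $H_{\Gamma'}(r)$ and $H_{\Gamma''}(r)$, and equality holds exactly when $1_{\Gamma'} \in \St(V^r)$. This proves (1). Part (2) follows, because $\St(k^\Gamma) = k^\Gamma$ and $\St(V^j) \subseteq \St(V^r)$ for $j \le r$.

The condition $\CB(r)$ says that $V^r$ does not contain the indicator function $1_p$ of any point $p$. Since $1_p V^r = k \cdot 1_p$, this is equivalent to $1_p \notin \St(V^r)$ for all $p$. Thus $r$-connected sets satisfy $\CB(r)$, and hence so do their unions.

Conversely, suppose that $\Gamma$ satisfies $\CB(r)$, and let $\Gamma_1, \ldots, \Gamma_\ell$ be the blocks of the partition defined by $\St(V^r)$. No block is a single point, and $V^r = \bigoplus_i 1_{\Gamma_i} V^r$. If a function on $\Gamma_i$ stabilizes $1_{\Gamma_i} V^r$, then its extension by zero stabilizes $V^r$, so the function is constant. Therefore each $\Gamma_i$ is $r$-connected.
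\end{proof}

\section{Finite sets of points and additive number theory}\label{add}

We now state the addition theorem that we need. It is due to Mirandola and Z\'emor \cite{MZ} and to Beck and Lecouvey \cite{BL}, following the version for field extensions by Hou, Leung and Xiang \cite{HLX}. We include the short proof, which is theirs.

\begin{theorem}\label{kneser}
If $U, W \subseteq k^\Gamma$ are subspaces that each contain a unit, then
\[
\dim UW \ge \dim U + \dim W - \dim \St(UW).
\]
\end{theorem}

The first step is a linear form of the Dyson transform.

\begin{lemma}\label{dyson}
If $1 \in U \cap W$, then there exist a subalgebra $B \subseteq k^\Gamma$ and a $B$-submodule $T \subseteq k^\Gamma$ such that $U \subseteq T \subseteq UW$ and
\[
\dim T + \dim B \ge \dim U + \dim W.
\]
\end{lemma}

\begin{proof}
We use induction on $\dim W$. If $UW \subseteq U$, take $T = U$ and let $B$ be the algebra generated by $W$. Otherwise, since $U$ is spanned by units, there is a unit $u \in U$ with $uW \not\subseteq U$. Set
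\[
U' = U + uW, \qquad W' = W \cap u^{-1} U.
\]
Both spaces contain $1$. We have $\dim W' < \dim W$ and $\dim U' + \dim W' = \dim U + \dim W$. Moreover, $U'W' \subseteq UW' + (uW')W \subseteq UW$. The induction hypothesis for $(U',W')$ now provides $B$ and $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{kneser}]
After multiplying $U$ by a unit, we may assume that $1 \in U$. For each unit $w \in W$, apply Lemma~\ref{dyson} to $(U, w^{-1}W)$ and multiply by $w$. This gives a subalgebra $B_w$ and a $B_w$-module $T_w$ with
\[
wU \subseteq T_w \subseteq UW, \qquad \dim T_w + \dim B_w \ge \dim U + \dim W.
\]
There are finitely many subalgebras, so for some $B$ the units $w$ with $B_w = B$ are Zariski dense in $W$. These units span $W$, so the corresponding modules $T_w$ add up to $UW$. Hence $B \subseteq \St(UW)$, and the inequality follows.
\end{proof}

\begin{example}\label{groups}
Let $G$ be a finite abelian group and let $k = \mathbb{C}$. Given a generating set $D \subseteq G$ containing $0$, let $\Gamma$ consist of the points $[\chi(a)]_{a \in D}$, where $\chi$ runs over the characters of $G$. Then $k^\Gamma$ is the group algebra of $G$, and $V^j$ is spanned by the $j$-fold sumset $jD$. Thus $H_\Gamma(j) = |jD|$, and $\St(V^j)$ is spanned by the periods of $jD$. The set $\Gamma$ satisfies $\CB(r)$ exactly when $rD \ne G$.

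In \cite{Sta}, $G$ is the group of lattice points in the fundamental parallelepiped of a lattice simplex, and the sets being added are defined by bounds on the age of these points. If the simplex has the integer decomposition property and $D$ is the set of points of age at most $1$, then the numbers $h_j$ are the coefficients of its $h^*$-polynomial.
\end{example}

\section{Proof of Theorem~\ref{planes}}\label{proof1}

We apply Theorem~\ref{kneser} to consecutive powers of $V$.

\begin{lemma}\label{increments}
If $\Gamma$ is $r$-connected, then $h_j \ge n$ for $1 \le j \le r$. Consequently $|\Gamma| \ge H_\Gamma(r) + 1 \ge nr+2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{components}, $\St(V^j) = k$. Theorem~\ref{kneser} with $U = V^{j-1}$ and $W = V$ gives $H_\Gamma(j) \ge H_\Gamma(j-1) + n$. Summing over $j$ gives $H_\Gamma(r) \ge nr+1$, and $|\Gamma| > H_\Gamma(r)$ by Lemma~\ref{components}.
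\end{proof}

Now let $\Gamma$ satisfy $\CB(r)$, and partition it into $r$-connected sets $\Gamma_1, \ldots, \Gamma_\ell$. Each has at least two points, so its span has dimension $n_i \ge 1$. Lemma~\ref{increments} gives $|\Gamma_i| \ge n_i r + 2$. If $|\Gamma| \le (d+1)r+1$, then
\[
r(n_1 + \cdots + n_\ell) \le |\Gamma| - 2\ell < (d+1)r.
\]
Hence the spans of the $\Gamma_i$ form a plane configuration of dimension at most $d$. This proves Theorem~\ref{planes}.

\section{Kneser's theorem revisited}\label{revisit}

For the rest of the paper, $k$ has characteristic zero. In this section we prove Theorem~\ref{lefschetz} and use it to limit how slowly the Hilbert function can grow.

For a unit $x \in V$, set $A = R/xR$. Then $A_j = V^j / xV^{j-1}$ has dimension $h_j$ for $j \ge 1$, and $h_1 = n$. For a vector space $W$ and a field extension $K/k$, we write $W_K = W \otimes_k K$.

As in Kneser's theorem, we show that a failure of the desired statement produces a non-trivial stabilizer. Here the stabilizer is found by differentiating with respect to $x$.

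\begin{lemma}\label{nilpotent}
Let $\Gamma$ be $r$-connected and let $x \in V$ be general. If $u \in V$ and $u^r \in xV^{r-1}$, then $u \in kx$.
\end{lemma}

\begin{proof}
Consider the locally closed set of pairs $(x,u) \in V \times V$ such that $x$ is a unit, $u \notin kx$ and $u^r/x \in V^{r-1}$. If the lemma fails, this set dominates the first factor, so its generic fiber is non-empty. Let $v_0, \ldots, v_n$ be a basis of $V$, let $\xi_0, \ldots, \xi_n$ be indeterminates, and put $x = \sum_i \xi_i v_i$. There are then a finite extension $K$ of $k(\xi_0, \ldots, \xi_n)$ and an element $u \in V_K$ with
\[
u \notin Kx, \qquad u^r/x \in V^{r-1}_K.
\]

Since the characteristic is zero, each derivation $\partial_i = \partial/\partial \xi_i$ extends to $K$. Let it act on $K^\Gamma$ coordinatewise. It preserves $W_K$ for every subspace $W \subseteq k^\Gamma$, and $\partial_i x = v_i$.

Set $t = u/x \in K^\Gamma$. We claim that
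\begin{equation}\label{claim}
t^m x^{r-1} V_K \subseteq V^r_K \qquad \text{for all } m \ge r.
\end{equation}
For $m=r$ this holds because $t^r x^{r-1} = u^r/x$. Assume \eqref{claim} for some $m \ge r$. Then $u^{m+1} x^{r-1-m} = t^m x^{r-1} u$ lies in $V^r_K$. Applying $\partial_i$, we obtain
\[
(m+1)\, t^m x^{r-1} \partial_i u + (r-1-m)\, t^{m+1} x^{r-1} v_i \in V^r_K .
\]
The first term lies in $V^r_K$ by \eqref{claim}, because $\partial_i u \in V_K$. Since $r-1-m \ne 0$, it follows that $t^{m+1} x^{r-1} v_i \in V^r_K$ for every $i$. This proves the claim.

The function $t \colon \Gamma \to K$ is not constant, since $u \notin Kx$. Choose a non-zero value $\lambda$ of $t$, and let $\Gamma' = t^{-1}(\lambda)$, a proper non-empty subset of $\Gamma$. Then
\[
1_{\Gamma'} = \Big( \frac{t}{\lambda} \Big)^{r} \prod_{\mu \in t(\Gamma) \smallsetminus \{\lambda\}} \frac{t-\mu}{\lambda-\mu}
\]
is a $K$-linear combination of powers $t^m$ with $m \ge r$. By \eqref{claim}, $1_{\Gamma'} x^r \in V^r_K$. Expand $x^r$ as a polynomial in $\xi_0, \ldots, \xi_n$ and compare coefficients. The multinomial coefficients are non-zero, so $1_{\Gamma'} v_0^{a_0} \cdots v_n^{a_n} \in V^r$ whenever $a_0 + \cdots + a_n = r$. Thus $1_{\Gamma'} \in \St(V^r)$, contradicting Lemma~\ref{components}.
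\end{proof}

\begin{proof}[Proof of Theorem~\ref{lefschetz}]
The first assertion is Lemma~\ref{nilpotent}. It says that the map $A_1 \to A_r$, $u \mapsto u^r$, is given by forms of degree $r$ with no common zero other than the origin. Such a map is a finite morphism. In characteristic zero, its differential at a general point $y$ is therefore injective. This differential is $u \mapsto r y^{r-1} u$.
\end{proof}

The next lemma combines Theorem~\ref{lefschetz} with a second differentiation. The latter is the familiar argument behind the Borel-fixedness of generic initial ideals; compare \cite{AM}.

\begin{lemma}\label{growth}
Let $\Gamma$ be $j$-connected and let $x$ be general. If $h_j \le n+j-2$, then $A_j = yA_{j-1}$ for general $y \in A_1$.
\end{lemma}

\begin{proof}
Let $w_1, \ldots, w_n$ be a basis of $A_1$. Put $K = k(\eta_1, \ldots, \eta_n)$ and $y = \sum_l \eta_l w_l$. The subspaces $F_i = y^{j-i} (A_i)_K$ form a chain
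\[
F_1 \subseteq F_2 \subseteq \cdots \subseteq F_j = (A_j)_K,
\]
and $\dim_K F_1 = n$ by Theorem~\ref{lefschetz}. Since $\dim_K F_j \le n+j-2$, we have $F_i = F_{i-1}$ for some $2 \le i \le j$.

If $i<j$, we show that $F_{i+1} = F_i$ as well. Given $a \in A_i$, write $y^{j-i} a = y^{j-i+1} b$ with $b \in (A_{i-1})_K$. Differentiating with respect to $\eta_l$ gives
\[
(j-i)\, y^{j-i-1} w_l a = (j-i+1)\, y^{j-i} w_l b + y^{j-i+1} \frac{\partial b}{\partial \eta_l} \in F_i .
\]
The products $w_l a$ span $A_{i+1}$, so $F_{i+1} = F_i$.

By induction, $F_j = F_{j-1}$. Thus multiplication $A_{j-1} \to A_j$ by the generic linear form is surjective, and the same holds for a general $y \in A_1$.
\end{proof}

\section{Proof of Theorem~\ref{curves}}\label{proof2}

In this section we prove Theorem~\ref{curves} and Corollary~\ref{picoco}. We replace the ambient space by the span of $\Gamma$, and write $R = S/I$ with $S = \Sym V$.

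We use the following criterion of Bayer and Stillman.

\begin{theorem}[{\cite[Theorem 1.10]{BS}}]\label{bs}
Let $J \subseteq S$ be a homogeneous ideal generated in degrees at most $i$. Suppose there are linear forms $l_1, \ldots, l_q$ such that $(J, l_1, \ldots, l_q)_i = S_i$ and
\[
\big( (J, l_1, \ldots, l_{p-1}) : l_p \big)_i = (J, l_1, \ldots, l_{p-1})_i \qquad \text{for } 1 \le p \le q.
\]
Then $J$ is $i$-regular.
\end{theorem}

The next lemma produces the curve. It is a variant of results of Bigatti, Geramita and Migliore \cite{BGM} and of Ahn and Migliore \cite{AM}.

\begin{lemma}\label{flat}
Let $\Gamma$ be $i$-connected, let $x \in V$ be a unit and let $y \in V$. If $A_i = yA_{i-1}$ and $h_{i+1} = h_i$, then $\Gamma$ lies on a connected curve of degree at most $h_i$.
\end{lemma}

\begin{proof}
Let $J$ be the ideal generated by the elements of $I$ of degree at most $i$. We check the hypotheses of Theorem~\ref{bs} for the forms $x,y$. Since $x$ is a non-zero-divisor on $R$,
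\[
(J:x)_i \subseteq (I:x)_i = I_i = J_i .
\]
From $A_i = yA_{i-1}$ we get $(J,x,y)_i = S_i$ and $A_{i+1} = yA_i$. As $h_{i+1} = h_i$, the map $y \colon A_i \to A_{i+1}$ is also injective. Hence
\[
\big( (J,x) : y \big)_i \subseteq \big( (I,x) : y \big)_i = (I,x)_i = (J,x)_i .
\]
Therefore $J$ is $i$-regular.

Let $X \supseteq \Gamma$ be the subscheme defined by $J$, and put $B = S/(J,x)$. We have $B_i = A_i$ and $B_{m+1} = yB_m$ for $m \ge i$. So for all $m \ge i$,
\[
\dim (S/J)_m - \dim (S/J)_{m-1} \le \dim B_m \le h_i .
\]
Thus $\dim X \le 1$, and the degrees of the one-dimensional components of $X$ add up to at most $h_i$.

Let $X_0$ be a connected component of $X$ that meets $\Gamma$. Regularity gives $H^1(\mathcal{I}_X(i)) = 0$, so $S_i \to H^0(\cO_X(i))$ is surjective. In particular, for each $f \in S_i$ there is a form of degree $i$ that agrees with $f$ on $X_0$ and vanishes on the rest of $X$. This means that $1_{\Gamma \cap X_0} \in \St(V^i)$, so $\Gamma \subseteq X_0$ by Lemma~\ref{components}. Since $X_0$ is connected and has at least two points, it has no isolated points. Its underlying reduced scheme is the required curve.
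\end{proof}

\begin{proof}[Proof of Theorem~\ref{curves}]
For $1 \le j \le r$, set $c_j = \min(j-1, \alpha, r-j)$. For each $1 \le a \le \alpha$, exactly $r-2a$ indices $j$ have $c_j \ge a$. Hence
\[
\sum_{j=1}^r c_j = \sum_{a=1}^{\alpha} (r-2a) = \alpha r - \alpha(\alpha+1).
\]
Since $H_\Gamma(r) = 1 + h_1 + \cdots + h_r$, the hypothesis \eqref{bound} implies that $h_j < n + c_j$ for some $j$. That is,
\[
h_j \le n+j-2, \qquad h_j \le n+\alpha-1, \qquad h_j < n+r-j .
\]

Fix a general $x \in V$. By the first inequality and Lemma~\ref{growth}, there is $y$ with $A_j = yA_{j-1}$. It follows that $A_i = yA_{i-1}$ for all $i \ge j$. Together with Lemma~\ref{increments}, this gives
\[
h_j \ge h_{j+1} \ge \cdots \ge h_r \ge n .
\]
By the third inequality, $j<r$ and the $r-j$ steps from $h_j$ to $h_r$ cannot all be strict. So $h_{i+1} = h_i$ for some $j \le i \le r-1$. Lemma~\ref{flat} now places $\Gamma$ on a connected curve of degree at most $h_i \le h_j \le n+\alpha-1$.

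The last assertion of the theorem follows from $H_\Gamma(r) \le |\Gamma|-1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{picoco}]
Put $\phi(e) = e(r+3-e)$, so that the hypothesis reads $0 < |\Gamma| < \phi(h)$. Since $\phi(h) = \phi(r+3-h)$, we may assume that $1 \le h \le \frac{r+3}{2}$. The function $\psi(e) = \phi(\min(e,h))$ is then concave on $[0,\infty)$ and vanishes at $0$, so it is subadditive.

Partition $\Gamma$ into $r$-connected sets $\Gamma_i$. Let $n_i$ be the dimension of the span of $\Gamma_i$, and let $e_i$ be the least degree of a curve containing $\Gamma_i$. We claim that $|\Gamma_i| \ge \psi(e_i)$. Write $e = \min(e_i,h)$.

If $e \le n_i$, then Lemma~\ref{increments} gives
\[
|\Gamma_i| \ge er+2 = \phi(e) + (e-1)(e-2) \ge \phi(e).
\]
If $e > n_i$, then $n_i \ge 2$, because a collinear set has $e_i = 1$. Set $\alpha = e - n_i$, so that $\alpha \le e-2 \le \frac{r-1}{2}$. The set $\Gamma_i$ lies on no curve of degree at most $e-1 = n_i+\alpha-1$. By Theorem~\ref{curves},
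\[
|\Gamma_i| \ge er + 2 - \alpha(\alpha+1) \ge er + 2 - (e-2)(e-1) = \phi(e).
\]
This proves the claim.

It follows that $\phi(h) > |\Gamma| \ge \sum_i \psi(e_i) \ge \psi\big(\sum_i e_i\big)$, and so $\sum_i e_i \le h-1$. The union of the curves containing the sets $\Gamma_i$ is the required curve.
\end{proof}

\section{Gorenstein sets and sharp examples}\label{last}

In this final section we prove Corollary~\ref{gorenstein} and show that Theorem~\ref{curves} is sharp. Both depend on the following observation.

\begin{lemma}\label{gorconn}
If the coordinate ring of $\Gamma$ is Gorenstein and its $h$-vector ends in degree $s \ge 2$, then $H_\Gamma(s-1) = |\Gamma|-1$ and $\Gamma$ is $(s-1)$-connected.
\end{lemma}

\begin{proof}
The first statement holds because $h_s = 1$. By a theorem of Davis, Geramita and Orecchia \cite{DGO}, such a set satisfies $\CB(s-1)$. Write $\Gamma$ as a disjoint union of $\ell$ sets that are $(s-1)$-connected, as in Lemma~\ref{components}. That lemma gives $H_\Gamma(s-1) \le |\Gamma|-\ell$, so $\ell = 1$.
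\end{proof}

\begin{proof}[Proof of Corollary~\ref{gorenstein}]
If $\dim R \ge 2$, then the quotient of $R$ by a general linear form is Gorenstein and has the same $h$-vector. By Bertini's theorem it is generically reduced, and it is therefore reduced, being Cohen--Macaulay. So we may assume that $R$ is the coordinate ring of a finite set $\Gamma$.

By Lemma~\ref{gorconn} and Theorem~\ref{lefschetz}, the map $y^{s-2} \colon A_1 \to A_{s-1}$ is injective. It is bijective because $h_1 = h_{s-1}$. Also $y^s \ne 0$ for general $y$, since the $s$-th powers of linear forms span $A_s$. For $s \le 4$, these two facts are the strong Lefschetz property.

If $s \le 3$, the $h$-vector is clearly an SI-sequence. If $s$ is $4$ or $5$, multiplication by $y$ is injective on $A_0$ and $A_1$. Then $(1, h_1-1, h_2-h_1)$ is the beginning of the Hilbert function of $A/yA$, so the $h$-vector is again an SI-sequence. Conversely, every SI-sequence is the $h$-vector of a reduced Gorenstein algebra of positive dimension, by \cite{MN}.
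\end{proof}

\begin{example}\label{sharp}
Let $n \ge 2$ and $1 \le \alpha \le \frac{r-1}{2}$. In a plane $\Pi \subseteq \PP^n$, let $Z$ be a transverse intersection of curves of degrees $\alpha+2$ and $r+1-\alpha$. By Lemma~\ref{gorconn}, $Z$ is $r$-connected and
\[
H_Z(r) = |Z|-1 = (2+\alpha)r + 1 - \alpha(\alpha+1).
\]
Choose a point $p \in Z$ and $n-2$ lines through $p$ that span $\PP^n$ together with $\Pi$. On each line choose at least $\max(r+2, n+\alpha)$ points, including $p$. Let $\Gamma$ be the union of $Z$ and all these points.

The chosen points on each line form an $r$-connected set, by Lemmas~\ref{gorconn} and~\ref{components}. An element of $\St(V^r)$ is therefore constant on $Z$ and on each line. All of these sets contain $p$, so $\Gamma$ is $r$-connected. Each line imposes at most $r$ further conditions on the forms of degree $r$ that vanish at $p$. Hence
\[
H_\Gamma(r) \le (n+\alpha)r - \alpha(\alpha+1) + 1,
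\]
and this upper bound exceeds the one in \eqref{bound} by exactly one.

Suppose that $\Gamma$ lies on a curve of degree at most $n+\alpha-1$. This curve must contain the $n-2$ lines. Its remaining components have total degree at most $\alpha+1$ and contain $Z \smallsetminus \{p\}$. A general linear projection onto $\Pi$ gives a plane curve of degree at most $\alpha+1 \le r$ through $Z \smallsetminus \{p\}$. By $\CB(r)$, this curve contains $Z$. That is impossible, since the ideal of $Z$ is generated in degrees at least $\alpha+2$. Thus the bound \eqref{bound} cannot be increased.
\end{example}

\end{document}
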